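\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{ex}[defin]{Example}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\sumX}{\sum_{\min X=0}}
\DeclareMathOperator{\Tr}{Tr}

\title{Large deviations for quantum spins: the sharp decay condition on a chain and failure in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

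\begin{document}
\maketitle

\begin{abstract}
We extend the theorem of Hiai, Mosonyi and Ogawa on the pressure with respect to a factorizing state, and we show where such extensions must stop. On a spin chain, for a class of infinite-range interactions, upper factorization gives the existence of the pressure and lower factorization gives the full large deviation principle. For few-body interactions that decay like $e^{-r\theta(r)}$ the exact condition is $\sum_k\theta(T_k)=\infty$, where $T_k$ is a tower of $k$ twos. For general many-body interactions superexponential decay is sufficient and exponential decay is not. In two or more dimensions the theorem is false: for every product state other than the trace there is a translation-invariant finite-range interaction that has no pressure and satisfies no large deviation principle. In particular, the quantum large deviation principle fails for Gibbs states at arbitrarily high temperature.
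\end{abstract}

\section{Introduction}

In a classical Gibbs state extensive observables satisfy a large deviation principle (LDP) in every dimension and at every temperature. A quantum observable need not commute with the density of the state, and the corresponding problem has been solved only in part. Its central object is the pressure $\lim|\Lambda|^{-1}\log\omega(e^{-H_\Lambda})$ of an interaction $\Phi$, with local Hamiltonians $H_\Lambda$, relative to a state $\omega$.

High-temperature Gibbs states were treated in \cite{NR,LRB}, for one-site observables or for small multiples of a general $\Phi$; the paper \cite{LRB} also covers Gibbs states on chains. Hiai, Mosonyi and Ogawa \cite[Theorem 5.1, Corollary 5.2]{HMO} proved that on a chain the pressure exists, and the large deviation upper bound holds, whenever $\Phi$ has finite range and $\omega$ has an upper factorization property. The full LDP was then obtained by Ogata \cite{Og} for Gibbs states and finitely correlated states, and by Ogata and Rey-Bellet \cite{ORB} for asymptotically decoupled states. For general non-commuting observables both papers require a chain and a finite range, and they leave higher dimensions open.

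We first remove the finite-range assumption (Theorem \ref{main}). Our interactions include all those with superexponential decay in the diameter. They also include few-body interactions that decay like $e^{-r\theta(r)}$, provided that
\begin{equation}\label{tower}
\sum_{k=0}^\infty\theta(T_k)=\infty,\qquad\text{where }T_0:=1,\quad T_{k+1}:=2^{T_k}.
\end{equation}
For these, a weak form of upper factorization yields the pressure and the upper bound, and a weak form of lower factorization yields the full LDP. This covers all finitely correlated states, and all Gibbs states of interactions in the same class. Upper factorization alone does not yield any LDP (Example \ref{upperonly}).

We then show that the hypotheses on the interaction and on the dimension are sharp (Theorem \ref{counter}). Let $\omega$ be any product state other than the trace. If \eqref{tower} fails, then the corresponding class of interactions on the chain contains one with no pressure and no LDP. In dimension $\nu\ge2$ there is such an interaction of finite range. Faithful product states are Gibbs states of one-site interactions, so the higher-dimensional problem has a negative answer, however high the temperature.

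The positive results rest on a bound for the complex-time evolution, of the kind proved by Araki \cite{Ar1} for finite range. The estimates of \cite{PP} give such a bound for superexponential decay. Scandi and Alhambra \cite{SA} recently proved it for exponentially decaying few-body interactions and disproved it for stretched exponentials. Our multiscale argument reaches below exponential decay and locates the threshold. From that bound we proceed by subadditivity, as in \cite{HMO,ORB}.

The counterexamples use Bouch's observation \cite{Bo} that suitable lattice trees can be grown in very many orders. Pettinari \cite{Pe} and Wesle \cite{We} used it to disprove the weak Gibbs conjecture in two dimensions, and \cite{We} also disproves the regularity conjecture. The facilitated spin flips of Section \ref{nonfaithful} appear in \cite{Pe}, and a return amplitude in a strong field appears in \cite{We}. Their results compare a KMS state with the local Gibbs states. To destroy the limit itself we add a parity mechanism. For faithful states, in which every local pattern has positive probability, we also need a constraint that no initial configuration can circumvent.

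Section \ref{prelim} fixes the setting and Section \ref{factsec} treats factorization. The two theorems are proved in Sections \ref{ldsec} and \ref{countersec}. The complex-time bound is in Appendix \ref{complex} and the trees are in Appendix \ref{trees}.

\section{Preliminaries}\label{prelim}

\subsection{Quantum spin systems}

Let $\C$ be the quasi-local algebra on $\Z^\nu$ with one-site algebra $M_D(\mathbb C)$, $D\ge2$, and let $\C_X$ be the algebra of a finite set $X$. Until Section \ref{countersec} we take $\nu=1$ and write $\gamma$ for the shift. Chains over a subalgebra of $M_D(\mathbb C)$, as in \cite{HMO}, are included by composing the state with the trace-preserving conditional expectation.

An \emph{interaction} is a translation-invariant family of self-adjoint elements $\Phi(X)\in\C_X$. We put $H_\Lambda:=\sum_{X\subset\Lambda}\Phi(X)$, $\Lambda_L:=[1,L]^\nu$ and $H_L:=H_{\Lambda_L}$. The diameter of $X$ is $d(X)$.

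\begin{defin}\label{adm}
A \emph{decay profile} is a non-increasing function $\theta:[0,\infty)\to(0,1]$ such that $r^\ep\theta(r)\to\infty$ for every $\ep>0$. We write $\Phi\in\B_\theta$ if
\[
\sumX\norm{\Phi(X)}\exp\big(|X|^2+d(X)\,\theta(d(X))\big)<\infty .
\]
An interaction on the chain is \emph{admissible} if it satisfies one of the following conditions.
\begin{enumerate}
\item[(A)] For some $\kappa>0$ and all $\lambda>0$, \ $\sumX\norm{\Phi(X)}e^{\lambda|X|+\kappa d(X)}<\infty$.
\item[(B)] $\Phi\in\B_\theta$ for a decay profile that satisfies \eqref{tower}.
\end{enumerate}
\end{defin}

Since $|X|\le d(X)+1$, condition (A) holds if $\sumX\norm{\Phi(X)}e^{\lambda d(X)}<\infty$ for all $\lambda$. If $\Phi(X)=0$ for $|X|>q$ and $\norm{\Phi(X)}\le Ce^{-d(X)\theta(d(X))}$, then $\Phi\in\B_{\theta/2}$. With $\log^*r:=\min\{k\ge1:T_k\ge r\}$, the profile $\theta(r)=(\log^*r)^{-s}$, $s\ge0$, satisfies \eqref{tower} exactly when $s\le1$.

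For every admissible $\Phi$ we have
\begin{equation}\label{moments}
\sumX(1+d(X))\,e^{b|X|}\norm{\Phi(X)}<\infty\qquad\text{for all }b\ge0 .
\end{equation}
In particular $W:=\sum_{X\ni0}\norm{\Phi(X)}$ is finite, and $\norm{H_\Lambda}\le W|\Lambda|$.

\subsection{Large deviation principle}\label{ldprelim}

Given a state $\omega$, let $\mu_L(B):=\omega\big(1_B(L^{-\nu}H_L)\big)$ for Borel sets $B\subset\R$. These measures are supported in a common compact interval. They satisfy the \emph{LDP} with a lower semicontinuous rate function $I$ if
\[
-\inf_{\operatorname{int}B}I\le\liminf_{L\to\infty}L^{-\nu}\log\mu_L(B)\le\limsup_{L\to\infty}L^{-\nu}\log\mu_L(B)\le-\inf_{\overline B}I
\]
for all $B$. The last inequality is the \emph{upper bound}. Whenever the limit exists we put
\begin{equation}\label{pressure}
F(t):=\lim_{L\to\infty}L^{-\nu}\log\omega\big(e^{tH_L}\big),\qquad F^*(x):=\sup_{t\in\R}\{tx-F(t)\}.
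\end{equation}
Thus $F(t)$ is the pressure of $-t\Phi$ with respect to $\omega$. Write $\mu_L(x,\delta):=\mu_L((x-\delta,x+\delta))$ and
\[
\underline s(x):=\inf_{\delta>0}\liminf_{L\to\infty}L^{-\nu}\log\mu_L(x,\delta),\qquad
\overline s(x):=\inf_{\delta>0}\limsup_{L\to\infty}L^{-\nu}\log\mu_L(x,\delta).
\]
We use three standard facts \cite[Theorems 2.3.6, 4.1.11, 4.3.1, 4.5.10]{DZ}.
\begin{enumerate}
\item[(L1)] If $F$ exists on $\R$, the upper bound holds with $I=F^*$.
\item[(L2)] If $\underline s=\overline s$, this function is upper semicontinuous and the LDP holds with $I=-\overline s$.
\item[(L3)] If the LDP holds, then $F$ exists on $\R$. If $I$ is also convex, then $I=F^*$.
\end{enumerate}

\section{Factorization of exponentials and of states}\label{factsec}

\begin{prop}\label{expfact}
Let $\Phi$ be admissible and $t\in\R$. There is a constant $B(t)=B(-t)$ such that, for all adjacent finite intervals $I$ and $J$,
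\[
e^{-B(t)}\,e^{tH_I}e^{tH_J}\le e^{tH_{I\cup J}}\le e^{B(t)}\,e^{tH_I}e^{tH_J}.
\]
\end{prop}

\begin{proof}
Let $H^0:=H_I+H_J$ and $V:=H_{I\cup J}-H^0$. Exactly $d(X)$ translates of a set $X$ straddle the cut between $I$ and $J$. By Lemma \ref{analytic} and \eqref{moments}, for $|s|\le|t|/2$ the operator $V(s):=e^{sH^0}Ve^{-sH^0}$ satisfies
\[
\norm{V(s)}\le v:=\sumX d(X)\,e^{b|X|}\norm{\Phi(X)}<\infty ,
\]
where $b$ depends only on $\Phi$ and $|t|$. For $E(s):=e^{sH_{I\cup J}}e^{-sH^0}$ we have $E'=EV(s)$ and $(E^{-1})'=-V(s)E^{-1}$. Hence $\norm{E(s)^{\pm1}}\le e^{v|s|}$. Since
\[
e^{tH_{I\cup J}}=e^{tH^0/2}\,E(t/2)^*E(t/2)\,e^{tH^0/2},
\]
the claim holds with $B(t)=v|t|$.
\end{proof}

In \cite{HMO} a translation-invariant state has the \emph{upper (lower) factorization property} if $\omega_{[1,km]}$ is bounded above (below) by $\beta^{k-1}\omega_{[1,m]}^{\otimes k}$ for a fixed $\beta>0$. We need less, and we do not assume translation invariance.

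\begin{defin}\label{asfact}
A state $\omega$ has \emph{asymptotic upper factorization} if there are integers $l_m\ge0$ and numbers $c_m\ge0$ with $(l_m+c_m)/m\to0$ such that
\[
\omega\Big(\prod_{j=0}^{k-1}\gamma^{j(m+l_m)}(a_j)\Big)\le e^{kc_m}\prod_{j=0}^{k-1}\omega(a_j)
\]
for all large $m$, all $k$, and all positive $a_j\in\C_{[1,m]}$. It has \emph{asymptotic lower factorization} if the reverse inequality holds with $e^{-kc_m}$ in place of $e^{kc_m}$.
\end{defin}

The factorization properties of \cite{HMO}, including the weak upper one, imply the corresponding asymptotic ones. The translation-invariant asymptotically decoupled states of \cite{ORB} have both.

By \eqref{moments} an admissible interaction $\Psi$ generates a dynamics and has bounded surface energy. It therefore has a unique KMS state, which is translation invariant and is the limit of the local Gibbs states; see \cite{Ar2} and \cite[Section 6.2]{BR}. We call it the Gibbs state of $\Psi$.

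\begin{lemma}\label{gibbs}
The Gibbs state $\varphi$ of an admissible interaction has the upper and lower factorization properties of \cite{HMO}.
\end{lemma}

\begin{proof}
Let $\varphi^G_I$ be the local Gibbs state of an interval $I$, and let $B:=B(1)$. Normalizing in Proposition \ref{expfact} gives
\[
e^{-2B}\varphi^G_I\otimes\varphi^G_J\le\varphi^G_{I\cup J}\le e^{2B}\varphi^G_I\otimes\varphi^G_J .
\]
Apply this at both ends of $I$ inside a growing interval. In the limit we get $e^{-4B}\varphi^G_I\le\varphi_I\le e^{4B}\varphi^G_I$. Hence $\varphi_{I\cup J}$ lies between $e^{-14B}\varphi_I\otimes\varphi_J$ and $e^{14B}\varphi_I\otimes\varphi_J$, and we iterate.
\end{proof}

\begin{lemma}\label{fcs}
Every $C^*$-finitely correlated state is a finite convex combination of states with asymptotic lower factorization.
\end{lemma}

\begin{proof}
We use the following result of \cite{FNW}, in the form given in the proof of \cite[Lemma 4.1]{Og}. The state is a finite convex combination of periodic states. After the sites are grouped into blocks of a suitable length $p$, each of these is generated by a triple $(\B,\E,\rho)$ with $\E(1\otimes b)\ge c\rho(b)1$ for some $c>0$ and all $b\ge0$.

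Let $\omega$ be such a component. For an observable $A$ on the first few blocks, let $\E_A:\B\to\B$ be the map obtained by iterating $\E$, so that $\omega(A)=\rho(\E_A(1))$. It is positive if $A\ge0$. Choose $m+l_m:=p\lceil m/p\rceil+p$. For positive $a\in\C_{[1,m]}$ and positive local $A$ supported in $[1,\infty)$, one full block separates $a$ from $\gamma^{m+l_m}(A)$. Thus
\[
\omega\big(a\,\gamma^{m+l_m}(A)\big)=\rho\big(\E_a(\E(1\otimes\E_A(1)))\big)\ge c\,\omega(a)\,\omega(A),
\]
and we iterate.
\end{proof}

\section{Pressure and large deviation principle}\label{ldsec}

\begin{thm}\label{main}
Let $\Phi$ be an admissible interaction and $\omega$ a state on the chain.
\begin{enumerate}
\item[(i)] If $\omega$ has asymptotic upper factorization, then $F(t)$ exists for all $t\in\R$, the function $F$ is convex and Lipschitz continuous, and $(\mu_n)$ satisfies the upper bound with rate function $F^*$.
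\item[(ii)] If $\omega$ has asymptotic lower factorization, then $F(t)$ exists for all $t\in\R$ and $(\mu_n)$ satisfies the full LDP with rate function $F^*$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix a large $m$, and let
\[
k:=\Big\lfloor\frac n{m+l_m}\Big\rfloor,\qquad G_n:=\sum_{j=0}^{k-1}\gamma^{j(m+l_m)}(H_m).
\]
At most $2k$ cuts divide $[1,n]$ into the $k$ blocks of length $m$, the gaps, and a remainder. The gaps and the remainder have total length at most $kl_m+m+l_m$. By Proposition \ref{expfact},
\begin{equation}\label{block}
e^{tH_n}\le e^{n\ep_{m,n}(t)}e^{tG_n},\qquad n\ep_{m,n}(t):=2kB(t)+|t|W(kl_m+m+l_m).
\end{equation}
The limit $\ep_m(t):=\lim_n\ep_{m,n}(t)$ is even in $t$, and for each $t$ it tends to $0$ as $m\to\infty$.

(i) By \eqref{block} and upper factorization,
\[
\limsup_{n\to\infty}\frac1n\log\omega(e^{tH_n})\le\ep_m(t)+\frac{c_m+\log\omega(e^{tH_m})}{m+l_m}.
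\]
Taking the lower limit in $m$ shows that $F(t)$ exists. It is a limit of convex functions with Lipschitz constant $W$, and (L1) gives the upper bound.

(ii) Fix $x_1,x_2\in\R$ and $\delta,t>0$, and let $x:=(x_1+x_2)/2$. Let $q_i$ be the spectral projection of $H_m/m$ for $(x_i-\delta,x_i+\delta)$. Let $Q$ be the product over the $k$ blocks of shifted copies of $q_1$ and $q_2$, used alternately. Then $Q$ commutes with $G_n$. If $m$ is large and $n\ge n_0(m)$, the spectrum of $G_n/n$ on the range of $Q$ lies in $[x-2\delta,x+2\delta]$.

Let $P_+$ and $P_-$ be the spectral projections of $H_n/n$ for $[x+3\delta,\infty)$ and $(-\infty,x-3\delta]$. We have $P_\pm\le e^{\pm t(H_n-nx)-3nt\delta}$, so \eqref{block} gives
\[
\norm{QP_\pm Q}\le e^{n(\ep_{m,n}(t)-t\delta)}.
\]
Put $P:=P_++P_-$, and apply the triangle inequality for the seminorm $\omega(A^*A)^{1/2}$ to $Q=Q(1-P)+QP$. This yields
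\[
\omega(Q)\le2\omega(1-P)+2\norm{QPQ}\le2\mu_n(x,3\delta)+4e^{n(\ep_{m,n}(t)-t\delta)}.
\]
We bound $\omega(Q)$ from below by lower factorization and let $n\to\infty$:
\[
\frac{\log\mu_m(x_1,\delta)+\log\mu_m(x_2,\delta)-2c_m}{2(m+l_m)}
\le\max\Big\{\liminf_{n\to\infty}\frac1n\log\mu_n(x,3\delta),\ \ep_m(t)-t\delta\Big\}.
\]
Now take the upper limit in $m$, then let $t\to\infty$, and finally let $\delta\to0$. The choice $x_1=x_2$ gives $\overline s(x)\le\underline s(x)$, so the LDP holds by (L2). The general choice then gives $\overline s(x)\ge(\overline s(x_1)+\overline s(x_2))/2$. Being upper semicontinuous, $\overline s$ is concave, and (L3) completes the proof.
\end{proof}

\begin{cor}
Every admissible interaction satisfies the LDP with respect to every $C^*$-finitely correlated state and with respect to the Gibbs state of every admissible interaction. Moreover, if $\omega$ and $\sigma$ are two such Gibbs states, with densities $\hat\omega_n$ and $\hat\sigma_n$ on $[1,n]$, then the minimal Bayesian error probability for discriminating between them satisfies
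\[
\lim_{n\to\infty}\frac1n\log P_{\min}(\omega_n:\sigma_n)=\min_{0\le t\le1}\lim_{n\to\infty}\frac1n\log\Tr\hat\omega_n^{1-t}\hat\sigma_n^t .
\]
\end{cor}

\begin{proof}
Use Theorem \ref{main}(ii) with Lemmas \ref{gibbs} and \ref{fcs}. A finite mixture of sequences that satisfy the LDP satisfies it with the minimum of their rate functions. By \cite[Theorem 6.1]{HMO} the last formula holds for all translation-invariant states with both factorization properties, so it follows from Lemma \ref{gibbs}.
\end{proof}

Upper factorization alone is not enough for an LDP, even with a non-convex rate function and even for a classical one-site observable.

\begin{ex}\label{upperonly}
Take the alphabet of pairs $(\xi,\eta)\in\{0,1\}^2$. Let $\pi$ be the product measure under which all bits are independent, with $\pi(\xi_i=1)=\ep$ and $\pi(\eta_i=1)=\ep^4$ for a small $\ep$. Put $\delta:=1/24$. The \emph{$\xi$-excess} of an interval $I$ is $\sum_{i\in I}(\xi_i-\delta)$, and the $\eta$-excess is defined likewise.

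A word is \emph{allowed} if, for every $j$, no subword of length at most $T_j$ contains both an interval of $\xi$-excess at least $\delta T_j$ and an interval of $\eta$-excess at least $\delta T_j$. A word is \emph{quiet} if both excesses of all its prefixes are non-positive. Let $Z_n\ge4^{-n}$ be the probability that a word of length $n$ is allowed. By the maximal ergodic inequality a word is quiet with probability at least $1-2\ep/\delta\ge1/2$. Both properties are decreasing events, so by Harris' inequality \cite{Ha} they hold together with probability at least $Z_n/2$.

Suppose that $u,w,v$ are allowed, $w$ is non-empty, and both $v$ and the reversal of $u$ are quiet. We claim that $uwv$ is allowed. An offending subword at scale $T_j$ must meet $w$. Neither of its two intervals lies inside $u$ or $v$, because the $T_j$ letters next to $w$ on either side contain at most $\delta T_j$ ones of each kind. Cutting the intervals down to $w$ does not lower their excess, so $w$ would not be allowed. This proves the claim.

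Hence, for an allowed $w$ of length $m$ and random $u,v$ of lengths $a,b$, the probability that $uwv$ is allowed lies in $[Z_aZ_b/4,Z_aZ_b]$. Summing over $w$ gives $Z_aZ_mZ_b/4\le Z_{a+m+b}\le Z_aZ_mZ_b$. Now condition a long word on being allowed, average over positions, and take a limit point. We obtain a translation-invariant measure $\omega$ that vanishes on words that are not allowed and satisfies
\[
\frac{\pi(w)}{4Z_m}\le\omega(w)\le\frac{4\pi(w)}{Z_m}\qquad\text{for allowed $w$ of length $m$}.
\]
Therefore $\omega(ww')\le256\,\omega(w)\omega(w')$, which is upper factorization.

Suppose that the averages of $\xi+2\eta$ satisfy an LDP with rate function $I$. An allowed word of length $n=T_j$ has $\sum\xi_i<2\delta n$ or $\sum\eta_i<2\delta n$. If its average exceeds $3/2-\delta$, the first case must hold, and then $\sum\eta_i>11n/16$. Such words have total $\omega$-probability at most $4\cdot16^n\ep^{11n/4}$. So the lower bound forces $I(3/2)\ge\frac{11}4\log\frac1\ep-\log16$.

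On the other hand, let $h:=T_{j}^2$ with $j$ large. The word $(1,0)^h(0,0)^{T_{j}}(0,1)^h$ is allowed, since its length $n$ is less than $\delta T_{j+1}$. Its average tends to $3/2$, and its $\omega$-probability is at least $4^{-n-1}\ep^{5n/2}$. So the upper bound forces $I(3/2)\le\frac52\log\frac1\ep+\log4$. For small $\ep$ this is a contradiction.
\end{ex}

\section{Non-existence of the pressure}\label{countersec}

\begin{thm}\label{counter}
Let $\omega$ be the product state on $\Z^\nu$ with one-site density $\rho\ne1/D$. In each of the following cases there is an interaction $\Phi$ of the stated kind for which $L^{-\nu}\log\omega(e^{H_L})$ does not converge, and for which $(\mu_L)$ therefore satisfies no LDP.
\begin{enumerate}
\item[(i)] $\nu\ge2$, and $\Phi$ has finite range.
\item[(ii)] $\nu=1$, and $\Phi\in\B_\theta$, where $\theta$ is any given decay profile that violates \eqref{tower}. If $\rho$ is not faithful, one can also require $\Phi(X)=0$ for $|X|>2$.
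\item[(iii)] $\nu=1$, $\rho$ is not faithful, and $\sumX\norm{\Phi(X)}e^{\lambda d(X)}<\infty$, where $\lambda>0$ is any given number.
\end{enumerate}
\end{thm}

Together with Theorem \ref{main}, this shows that for any non-tracial product state on the chain, the LDP holds throughout $\B_\theta$ if and only if \eqref{tower} holds. For the trace state the LDP holds for finite-range interactions in every dimension \cite[Section 4.2]{ORB}. So for $\nu\ge2$ the trace is the only product state for which it holds for all such interactions.

\subsection{The common scheme}\label{scheme}

We work in an eigenbasis of $\rho$, whose elements we call letters. A configuration $\sigma$ assigns a letter to each site of $\Lambda_L$, and $p(\sigma)$ is the product of the corresponding eigenvalues. With $H:=H_L$,
\[
\omega(e^H)=\sum_\sigma p(\sigma)\,(e^H)_{\sigma\sigma}.
\]
All matrix entries of $H$ will be non-negative. A \emph{move} is a transition between distinct configurations with a positive entry. The configurations reachable from $\sigma$ by moves span an invariant subspace, so
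\begin{equation}\label{rowsum}
(e^H)_{\sigma\sigma}\le\exp\Big(\max_{\sigma'\text{ reachable from }\sigma}\ \sum_{\sigma''}H_{\sigma'\sigma''}\Big).
\end{equation}

We fix an integer $R\ge1$ and compare the sizes $L=MR$ for odd and for even $M$. The \emph{slots} are the $N:=L^\nu/R$ sites $x\in\Lambda_L$ with $x_1\equiv1\pmod R$. For even $M$ they split into two families,
\[
x_1=1+2Ri\qquad\text{and}\qquad x_1=L-R+1-2Ri,\qquad0\le i<M/2 .
\]
We cover the slots by a forest whose roots lie on the two faces $x_1=1$ and $x_1=L-R+1$. The displacement from a vertex to its parent is denoted by $z$, and it carries a weight $J(z)\le1$.
\begin{itemize}
\item For $\nu\ge2$, use the tree of Lemma \ref{twotrees}(i) in the coordinates $(i,x_2-1)$, for each family and each value of $(x_3,\dots,x_\nu)$. Here $z\in\{2Re_1,-2Re_1,-e_2\}$ and $J(z):=1$.
\item For $\nu=1$, use the tree of Lemma \ref{twotrees}(ii) in the coordinate $i$, for each family. A vertex of level $k$ has $z=\pm2R\ell_k$, where $\ell_k=T_k^2$. We put $J(z):=e^{-2d_k\theta(d_k)}$ with $d_k:=2R\ell_k+R-1$.
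\end{itemize}
In both cases the first coordinate of $z$ is a multiple of $2R$.

Give the roots weight $1$, and let $\Gamma$ be the cost of this forest, as defined in Lemma \ref{hook}. Then
\begin{equation}\label{cost}
\Gamma\le K_RN+o(N)\quad\text{as }M\to\infty,\qquad\text{with }\ K_R/R\to0\quad\text{as }R\to\infty .
\end{equation}
Indeed, for $\nu\ge2$ Lemma \ref{twotrees}(i) gives $K_R=5$. For $\nu=1$ there are at most $N/\ell_k$ vertices of level $k$, and $RT_k\le d_k\le3R\ell_k$. Lemma \ref{twotrees}(ii) then allows us to take
\[
K_R=\sum_{k\ge0}\frac{\log\ell_{k+1}}{\ell_k}+6R\sum_{k\ge0}\theta(RT_k).
\]
The first sum equals $\sum_k2\log2/T_k<\infty$. Since \eqref{tower} fails, the second sum is finite and tends to $0$ as $R\to\infty$, by dominated convergence.

\subsection{Non-faithful states}\label{nonfaithful}

Let $R=1$. Let the letter $0$ have eigenvalue $p_0>0$ and the letter $1$ have eigenvalue $0$. Write $P_x:=|1\rangle\langle1|$ and $Y_x:=|0\rangle\langle1|+|1\rangle\langle0|$ at the site $x$. For $g>0$ let $\Phi$ consist of all translates of the terms
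\[
gP_x+2Y_x\ \text{ on }\{x\},\qquad-Y_x-Y_{x+e_1}\ \text{ on }\{x,x+e_1\},\qquad J(z)Y_xP_{x+z}\ \text{ on }\{x,x+z\},
\]
where $z$ runs over the displacements listed above. Terms with the same support are added. This is a pair interaction. It has finite range for $\nu\ge2$ and belongs to $\B_\theta$ for $\nu=1$. The unconditional flips $Y_x$ cancel except on the two faces, so for $L\ge2$
\[
H=g\sum_xP_x+\sum_{x,z}J(z)Y_xP_{x+z}+\sum_{x_1\in\{1,L\}}Y_x .
\]

Let $L$ be odd and $p(\sigma)>0$, so that $\sigma$ contains no letter $1$. A site with even $x_1$ can flip only if another such site carries the letter $1$. Hence none of these sites ever flips. With $C:=\sum_zJ(z)<\infty$, the bound \eqref{rowsum} gives
\[
\limsup_{L\text{ odd}}L^{-\nu}\log\omega(e^H)\le g/2+C+1 .
\]

Let $L$ be even, and let $\sigma^0$ and $\sigma^1$ be the constant configurations with letters $0$ and $1$. A root can always flip, and any other vertex can flip once its parent has. By Lemma \ref{hook},
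\[
(e^H)_{\sigma^0\sigma^0}\ge\big((e^{H/8})_{\sigma^0\sigma^1}\big)^2(e^{3H/4})_{\sigma^1\sigma^1}\ge(8^{-N}e^{-\Gamma})^2e^{3gN/4}.
\]
Therefore
\[
\liminf_{L\text{ even}}L^{-\nu}\log\omega(e^H)\ge3g/4-2K_1-2\log8+\log p_0 .
\]
For large $g$ this exceeds the bound for odd $L$, which proves (i) and (ii) for non-faithful $\rho$.

For (iii), replace the terms $J(z)Y_xP_{x+z}$ by
\[
e^{-(2\lambda+1)r}P_xY_{x+2}Y_{x+4}\cdots Y_{x+2r},\qquad r\ge1,
\]
and their mirror images. The required decay holds, and the bound for odd $L$ holds with $C=2\sum_{r\ge1}e^{-r}$. For $L=2r+2$ four moves lead from $\sigma^0$ to $\sigma^1$: flip the site $1$, the other odd sites, the site $L$, and the other even sites. Hence $(e^{H/8})_{\sigma^0\sigma^1}\ge8^{-4}e^{-(2\lambda+1)L}/4!$, and we conclude as before.

\subsection{Faithful states}

Now the initial configuration may contain any seed. We therefore use three spin values $-,0,+$, and we let each spin be controlled by a single parent that never changes. The spins and the pointers to their parents are encoded in long words.

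\medskip\noindent\emph{Cells.}
Choose letters $\la,\lb$ with eigenvalues $p_\la>p_\lb>0$, and put $\chi:=\frac14(p_\la-p_\lb)\log(p_\la/p_\lb)$. For a large integer $q$ consider the words of length $R:=q^2+q+1$ of the form
\[
\la^q\,\lb\,(*^{q-1}\lb)^q ,
\]
where each $*$ is an arbitrary letter. Such a word ends in $\lb$ and contains $\la^q$ only at its start. Hence two occurrences of such words never overlap; this is a synchronizing code in the sense of \cite{Gi}.

Let $m:=q(q-1)-5$. Let $U$ be the set of words $u$ of length $m$ in which the number of $\la$'s exceeds the number of $\lb$'s by at least $(p_\la-p_\lb)m/2$. Let $\bar u$ be $u$ with $\la$ and $\lb$ interchanged. Then $p(U)\to1$ as $q\to\infty$, and $p(\bar u)\le e^{-2\chi m}p(u)$ for $u\in U$.

We use a set of at most eight \emph{labels} $c$, specified below, and the \emph{spins} $s\in\{-,0,+\}$. For $u\in U$ define the word $w(c,s,u)$ as follows. The first five starred places encode the pair $(c,s)$ injectively in the letters $\la,\lb$. The other $m$ starred places carry $u$ if $s=-$, and $\bar u$ otherwise. Then
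\begin{equation}\label{weights}
\sum_{u\in U}p(w(c,-,u))\ge p_\lb^{\,2q+6}\,p(U),\qquad
\ep:=\sum_{c,\,u,\,s\ne-}p(w(c,s,u))\le16e^{-2\chi m}.
\end{equation}

Let $I_x:=\{x,x+e_1,\dots,x+(R-1)e_1\}$. A configuration has a \emph{cell} at $x$ if it reads some $w(c,s,u)$ on $I_x$. Distinct cells are disjoint. For the same reason, changing the spin of a cell neither creates nor destroys another cell. On $I_x$ define
\[
P^\pm_x:=\sum_{c,u}|w(c,\pm,u)\rangle\langle w(c,\pm,u)|,\qquad
Y^\pm_x:=\sum_{c,u}\big(|w(c,\pm,u)\rangle\langle w(c,0,u)|+\text{h.c.}\big),
\]
and let $Y_x:=Y^+_x+Y^-_x$.

\medskip\noindent\emph{Parents.}
The positions and labels of the cells assign at most one displacement $z$ to each cell.

For $\nu\ge2$ the label is itself one of the three displacements.

For $\nu=1$ a label consists of a sign $\varsigma$ and two bits, called the flag and the mark. An unflagged cell has $z=2R\varsigma\ell_0$. A flagged cell at $x$ has $z=2R\varsigma\ell_k$, $k\ge1$, if there are cells at $x+2R\varsigma\ell_j$ for all $0\le j<k$, and the only marked one among them is the one with $j=k-1$. At most one $k$ qualifies.

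For even $M$, the forest of Section \ref{scheme} can be realized by putting a suitably labelled cell in every slot. This is clear for $\nu\ge2$. For $\nu=1$ let all signs point towards the root. Flag the vertices of positive level, and mark a vertex $i$ of level $j$ if $i+\ell_j$ has level $j+1$. If $i$ has level $k$ and $j<k$, then $i-\ell_j$ has level $j$, so it is marked exactly when $j=k-1$, as required. The labels of the roots are arbitrary.

\medskip\noindent\emph{The interaction.}
Let $\Pi_{x,z}$ be the projection onto the configurations with a cell at $x$ whose displacement is $z$. It commutes with $Y^\pm_x$ and $P^\pm_{x+z}$. Put $g:=\chi R$, and let $\Phi$ consist of all translates of
\[
gP^+_x+2Y_x\ \text{ on }I_x,\qquad-Y_x-Y_{x+e_1}\ \text{ on }I_x\cup I_{x+e_1},
\]
and of
\[
A_{x,z}:=J(z)\,\Pi_{x,z}\big(Y^+_xP^+_{x+z}+Y^-_xP^-_{x+z}\big)
\]
on the union of the intervals that it involves. For $\nu\ge2$ the range is finite. For $\nu=1$ and $z=\pm2R\ell_k$, this union has at most $(k+2)R$ sites and diameter $d_k$. Since $\sum_k\exp\big((k+2)^2R^2-d_k\theta(d_k)\big)<\infty$, we have $\Phi\in\B_\theta$. For $L>R$,
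\[
H=g\sum_xP^+_x+\sum_{x,z}A_{x,z}+\sum_{x_1\in\{1,\,L-R+1\}}Y_x ,
\]
where all sums run over terms supported in $\Lambda_L$. Each move changes the spin of one cell, and it preserves all positions, labels and displacements. Away from the two faces, a cell can move between $0$ and $\pm$ only while its parent, the cell at $x+z$, has spin $\pm$.

\medskip\noindent\emph{Odd $M$.}
Call a cell \emph{shielded} if $x_1\not\equiv1\pmod{2R}$. Since $M$ is odd, no cell on the two faces is shielded. The parent of a shielded cell is shielded.

We claim that along a sequence of moves no shielded cell takes both values $-$ and $+$. Otherwise, consider the first one to do so. It has made a move between $-$ and $0$, and a move between $0$ and $+$. Its parent had spin $-$ at one of these moves and spin $+$ at the other. So the parent took both values earlier, which is a contradiction.

Let $Z(\sigma)$ be the number of cells of $\sigma$ with spin $0$ or $+$. There are at most $(M+1)L^{\nu-1}/2$ unshielded cells. By the claim, a configuration reachable from $\sigma$ has at most $(M+1)L^{\nu-1}/2+Z(\sigma)$ cells of spin $+$. It has at most $N$ cells in all, and each contributes at most $3$ to the off-diagonal row sum. By \eqref{rowsum},
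\[
(e^H)_{\sigma\sigma}\le\exp\big(g(M+1)L^{\nu-1}/2+gZ(\sigma)+3N\big).
\]
The events that there is a cell of spin $0$ or $+$ at $x$ have probability $\ep$. They are independent for disjoint intervals $I_x$ and incompatible for overlapping ones. Expanding $e^{gZ}$ as a product over $x$ therefore gives $\sum_\sigma p(\sigma)e^{gZ(\sigma)}\le(1+\ep e^g)^{L^\nu}$. Hence
\begin{equation}\label{odd}
\limsup_{M\text{ odd}}L^{-\nu}\log\omega(e^H)\le\frac\chi2+\frac3R+\ep e^g .
\end{equation}

\medskip\noindent\emph{Even $M$.}
Let $\sigma^-$ have a cell of spin $-$ in every slot, with labels that realize the forest and with arbitrary words $u\in U$. By \eqref{weights} these configurations have total probability at least $(p_\lb^{\,2q+6}p(U))^N$. Let $\sigma^0$ and $\sigma^+$ be obtained from $\sigma^-$ by setting all spins to $0$ and to $+$.

Starting from $\sigma^0$, a root can move to $\pm$ at any time, and any other cell can do so once its parent has. Lemma \ref{hook} gives $(e^{H/16})_{\sigma^0\sigma^\pm}\ge16^{-N}e^{-\Gamma}$. We follow the route $\sigma^-\to\sigma^0\to\sigma^+\to\sigma^0\to\sigma^-$ and spend time $3/4$ at $\sigma^+$. As $H$ is symmetric, this yields
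\[
(e^H)_{\sigma^-\sigma^-}\ge(16^{-N}e^{-\Gamma})^4\,e^{3gN/4}.
\]
Hence
\begin{equation}\label{even}
\liminf_{M\text{ even}}L^{-\nu}\log\omega(e^H)\ge\frac{3\chi}4-\frac{4K_R+4\log16-(2q+6)\log p_\lb-\log p(U)}R .
\end{equation}

As $q\to\infty$ we have $m/R\to1$, so $\ep e^g\to0$ by \eqref{weights}. Thus the right-hand side of \eqref{odd} tends to $\chi/2$. By \eqref{cost}, the right-hand side of \eqref{even} tends to $3\chi/4$. For a large fixed $q$ the limit \eqref{pressure} therefore does not exist at $t=1$. In all cases, (L3) now excludes an LDP. This completes the proof of Theorem \ref{counter}.\qed

\section{Concluding remarks}

The proof of Theorem \ref{main} uses admissibility only through \eqref{moments} and Lemma \ref{analytic}. By Theorem \ref{counter}(ii), that lemma must fail for some pair interaction in $\B_\theta$ whenever \eqref{tower} fails. So \eqref{tower} is also the exact threshold for the complex-time bound, between the two regimes found in \cite{SA}.

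We leave three questions open. First, our counterexamples are boundary effects for the Hamiltonians $H_\Lambda=\sum_{X\subset\Lambda}\Phi(X)$ used in \cite{LRB,HMO,Og,ORB}, and we do not know what happens with periodic boundary conditions. Second, for faithful states on the chain our counterexample has terms on about $\log^*r$ cells at range $r$. We do not know whether pair interactions suffice there, as they do for non-faithful states. Third, we have not shown that $F$ is differentiable, which \cite{Og} proves for finite-range interactions in Gibbs states and in mixing finitely correlated states.

\appendix

\section{Complex-time evolution}\label{complex}

\begin{lemma}\label{analytic}
Let $\Phi$ be admissible and $t>0$. There is $b<\infty$ such that
\[
\norm{e^{zH}Ae^{-zH}}\le e^{b|S|}\norm A
\]
for all complex $z$ with $|z|\le t$, all finite non-empty $S\subset\Z$, all $A\in\C_S$, and every sum $H$ of the terms $\Phi(X)$ over a finite family of sets $X$.
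\end{lemma}

\begin{proof}
Put $w(X):=\norm{\Phi(X)}$ and $\alpha:=4t$. Choose a finite set $\Lambda$ that contains $S$ and all sets of the family. On functions of non-empty subsets of $\Lambda$ define
\[
(\mathcal Lf)(S):=\sum_{X\subset\Lambda,\ X\cap S\ne\emptyset}w(X)f(S\cup X).
\]
A nested commutator vanishes unless each new term meets the support built so far. The commutator expansion therefore gives
\begin{equation}\label{growth}
\norm{e^{zH}Ae^{-zH}}\le\norm A\,(e^{\alpha\mathcal L/2}1)(S).
\end{equation}
We bound the right-hand side by a supersolution that measures $S$ on several scales at once.

\medskip\noindent\emph{Step 1: the scales.} Let
\[
\mathcal M(\lambda,a,R):=\sumX(1+d(X))\,w(X)\exp\big(\lambda|X|+a\min\{d(X),R|X|\}\big).
\]
We claim that there are $K$, $a_k>0$ and $R_k\ge2$ such that, with $\lambda_k:=\sum_{1\le j<k}a_jR_j$,
\begin{equation}\label{scales}
\sum_{k=1}^Ka_k\ge\alpha W,\qquad a_kR_k\ge4\alpha\,\mathcal M(\lambda_k,a_k,R_k)\quad(1\le k\le K).
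\end{equation}
Under (A) take $a_k:=\kappa/2$. Then $\mathcal M(\lambda,\kappa/2,R)$ is bounded in $R$ for each $\lambda$, so the $R_k$ can be chosen one after another.

Under (B) put $a(R):=\theta(R^3)/2$. For large $R$ and every $X$, writing $d=d(X)$, we have
\[
a(R)\min\{d,R|X|\}\le\tfrac12\big(|X|^2+d\,\theta(d)\big).
\]
This is clear if $|X|\ge R$ or $d\le R^3$. In the remaining case, $R|X|\le R^2\le d^{2/3}\le d\,\theta(d)$. Also $\lambda|X|\le(\lambda^2+|X|^2)/2$, and $(1+d)e^{-d\theta(d)/2}$ is bounded. Hence $\mathcal M(\lambda,a(R),R)\le Ce^{\lambda^2/2}$ for large $R$, with $C$ independent of $\lambda$ and $R$.

Take $R_k:=T_{j+2k}$ for $k\ge0$, and $a_k:=a(R_k)$, with $j$ large. Then $\lambda_k\le R_{k-1}$, $a_kR_k\ge R_k^{1/2}$ and $R_k=2^{2^{R_{k-1}}}$. So the second condition in \eqref{scales} holds for all $k\ge1$. Moreover $2a_k\ge\theta(T_{j+2k+1})$, and the sum of these terms diverges by \eqref{tower} and monotonicity. Thus the first condition holds for large $K$.

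\medskip\noindent\emph{Step 2: fattened sets.} For $r\ge1$ let $V_r(S)$ be the Lebesgue measure of $S+[0,r]$. Call the distances between consecutive points of $S$ its gaps. Then
\[
V_r(S)=r+\sum_{\text{gaps }y}\min\{y,r\},\qquad|S|\le V_r(S)\le r|S|.
\]
Except at finitely many $r$, the derivative $\partial_rV_r(S)$ equals $N_r(S):=1+\#\{\text{gaps}>r\}$. If $X$ meets $S$, then
\begin{equation}\label{increment}
0\le V_r(S\cup X)-V_r(S)\le V_r(X)-r\le\min\{d(X),r|X|\}.
\end{equation}
Suppose that this increment is positive. Then $X$ has a point outside the convex hull of $S$, or inside a gap longer than $r$. Since $X$ also meets $S$, the convex hull of $X$ contains one of at most $2N_r(S)$ points: the two extreme points of $S$ and the ends of these gaps. For a given shape $X$, this is the case for at most $2N_r(S)(1+d(X))$ translates.

\medskip\noindent\emph{Step 3: the supersolution.} For $u\in[1/2,1]$ put
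\[
f_u(S):=u\sum_{k=1}^Ka_kV_{uR_k}(S).
\]
This is continuous and piecewise smooth in $u$, and where it is differentiable,
\[
\partial_uf_u(S)\ge|S|\sum_ka_k+\frac12\sum_ka_kR_kN_{uR_k}(S).
\]
Classify the sets $X$ that meet $S$ by the largest $k$ for which $V_{uR_k}(S\cup X)>V_{uR_k}(S)$. Those with no such $k$ do not change $f_u$, and their total weight is at most $W|S|$. For a set in class $k$, \eqref{increment} gives
\[
f_u(S\cup X)-f_u(S)\le\lambda_k|X|+a_k\min\{d(X),R_k|X|\}.
\]
By the count in Step 2 and by \eqref{scales},
\[
\alpha\,e^{-f_u(S)}(\mathcal Le^{f_u})(S)\le\alpha W|S|+2\alpha\sum_kN_{uR_k}(S)\,\mathcal M(\lambda_k,a_k,R_k)\le\partial_uf_u(S).
\]
Since $\mathcal L$ has non-negative entries, it follows that $u\mapsto e^{\alpha(1-u)\mathcal L}e^{f_u}$ is pointwise non-decreasing. Therefore
\[
e^{\alpha\mathcal L/2}1\le e^{\alpha\mathcal L/2}e^{f_{1/2}}\le e^{f_1}.
\]
By \eqref{growth} the lemma holds with $b:=\sum_{k=1}^Ka_kR_k$.
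\end{proof}

\section{Trees}\label{trees}

In a rooted forest, let $h(v)$ be the number of descendants of $v$, including $v$ itself. An ordering of the vertices is \emph{increasing} if parents precede their children. The next lemma is the counting device of \cite{Bo,Pe}, with weights.

\begin{lemma}\label{hook}
Let $H$ have non-negative entries, and let $\sigma,\sigma'$ be configurations that differ exactly at the $N$ vertices of a forest. Suppose that changing these vertices one by one from their values in $\sigma$ to those in $\sigma'$, in any increasing order, is a sequence of moves in which the move at $v$ has entry at least $J_v>0$. Then for $s>0$,
\[
(e^{sH})_{\sigma\sigma'}\ge s^Ne^{-\Gamma},\qquad\text{where the \emph{cost} is}\quad\Gamma:=\sum_v\log\frac{h(v)}{J_v}.
\]
\end{lemma}

\begin{proof}
There are $N!/\prod_vh(v)$ increasing orderings \cite[Section 5.1.4, Exercise 20]{Kn}. Each contributes at least $\prod_vJ_v$ to $(H^N)_{\sigma\sigma'}$, and $(e^{sH})_{\sigma\sigma'}\ge s^N(H^N)_{\sigma\sigma'}/N!$.
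\end{proof}

\begin{lemma}\label{twotrees}
\leavevmode
\begin{enumerate}
\item[(i)] The rectangle $\{0,\dots,n_1-1\}\times\{0,\dots,n_2-1\}$ has a spanning tree rooted at the origin, in which the parent of $(i,j)$ is $(i-1,j)$ or $(i,j-1)$, and
\[
\sum_v\log h(v)\le5n_1n_2+(n_1+n_2)\log(n_1n_2).
\]
\item[(ii)] Let $\ell_k:=T_k^2$. Define the \emph{level} of an integer $i\ge1$ as the largest $k$ such that $\ell_k$ divides $i$, and let the parent of $i$ be $i-\ell_k$. This makes $\{0,\dots,n-1\}$ a tree rooted at $0$, in which every vertex of level $k$ has $h\le\ell_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v_2$ be the $2$-adic valuation, with $v_2(0)=\infty$. Let the parent of $(i,j)\ne(0,0)$ be $(i,j-1)$ if $v_2(i)>v_2(j)$, and $(i-1,j)$ otherwise. The quantity $k(i,j):=\max\{v_2(i),v_2(j)\}$ does not decrease towards the root. So if $k=k(i,j)$ is finite, the path to $(i,j)$ from any descendant avoids the lines on which a coordinate is a multiple of $2^{k+1}$. Hence
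\[
h(i,j)\le4^{k+1}\le4^{v_2(i)+v_2(j)+1}.
\]
Since $\sum_{i=1}^{n-1}v_2(i)\le n$, the points off the axes contribute at most $3n_1n_2\log4\le5n_1n_2$. On the axes we use $h\le n_1n_2$.

(ii) Each $\ell_k$ divides $\ell_{k+1}$, so levels do not decrease towards the root. A step from a vertex of level $j\le k$ joins consecutive multiples of $\ell_j$, so it cannot jump over a multiple of $\ell_{k+1}$. Thus all descendants of a vertex of level $k$ lie between the same two consecutive multiples of $\ell_{k+1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar1} H.~Araki: \emph{Gibbs states of a one dimensional quantum lattice}; Commun. Math. Phys. \textbf{14}, 120--157 (1969)

\bibitem{Ar2} H.~Araki: \emph{On uniqueness of KMS states of one-dimensional quantum lattice systems}; Commun. Math. Phys. \textbf{44}, 1--7 (1975)

\bibitem{Bo} G.~Bouch: \emph{Complex-time singularity and locality estimates for quantum lattice systems}; J. Math. Phys. \textbf{56}, 123303 (2015); arXiv:1011.1875

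\bibitem{BR} O.~Bratteli, D.~W.~Robinson: \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed.; Springer (1997)

\bibitem{DZ} A.~Dembo, O.~Zeitouni: \emph{Large Deviations Techniques and Applications}, 2nd ed.; Springer (1998)

\bibitem{FNW} M.~Fannes, B.~Nachtergaele, R.~F.~Werner: \emph{Finitely correlated states on quantum spin chains}; Commun. Math. Phys. \textbf{144}, 443--490 (1992)

\bibitem{Gi} E.~N.~Gilbert: \emph{Synchronization of binary messages}; IRE Trans. Inform. Theory \textbf{6}, 470--477 (1960)

\bibitem{Ha} T.~E.~Harris: \emph{A lower bound for the critical probability in a certain percolation process}; Proc. Cambridge Philos. Soc. \textbf{56}, 13--20 (1960)

\bibitem{HMO} F.~Hiai, M.~Mosonyi, T.~Ogawa: \emph{Large deviations and Chernoff bound for certain correlated states on a spin chain}; J. Math. Phys. \textbf{48}, 123301 (2007); arXiv:0706.2141

\bibitem{Kn} D.~E.~Knuth: \emph{The Art of Computer Programming, Vol.~3}, 2nd ed.; Addison-Wesley (1998)

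\bibitem{LRB} M.~Lenci, L.~Rey-Bellet: \emph{Large deviations in quantum lattice systems: one-phase region}; J. Stat. Phys. \textbf{119}, 715--746 (2005)

\bibitem{NR} K.~Neto\v{c}n\'y, F.~Redig: \emph{Large deviations for quantum spin systems}; J. Stat. Phys. \textbf{117}, 521--547 (2004)

\bibitem{Og} Y.~Ogata: \emph{Large deviations in quantum spin chains}; Commun. Math. Phys. \textbf{296}, 35--68 (2010); arXiv:0803.0113

\bibitem{ORB} Y.~Ogata, L.~Rey-Bellet: \emph{Ruelle--Lanford functions and large deviations for asymptotically decoupled quantum systems}; Rev. Math. Phys. \textbf{23}, 211--232 (2011); arXiv:1009.4491

\bibitem{PP} D.~P\'erez-Garc\'ia, A.~P\'erez-Hern\'andez: \emph{Locality estimates for complex time evolution in 1D}; Commun. Math. Phys. \textbf{399}, 929--970 (2023); arXiv:2004.10516

\bibitem{Pe} L.~Pettinari: \emph{A finite-range, translation-invariant counterexample to weak Gibbsianity}; arXiv:2610.41871 (2026)

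\bibitem{SA} M.~Scandi, \'A.~M.~Alhambra: \emph{Statistical mechanics of one-dimensional long range quantum systems: complex time evolution and transfer operators}; arXiv:2612.13803 (2026)

\bibitem{We} M.~Wesle: \emph{A counterexample to the weak Gibbs and regularity conjectures}; arXiv:2611.06617 (2026)

\end{thebibliography}
\end{document}
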